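\documentclass[reqno,12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\sB}{{\mathcal{B}}}
\newcommand{\sG}{{\mathcal{G}}}
\newcommand{\sO}{{\mathcal{O}}}
\newcommand{\sS}{{\mathcal{S}}}
\newcommand{\sT}{{\mathcal{T}}}
\newcommand{\sU}{{\mathcal{U}}}
\newcommand{\sX}{{\mathcal{X}}}
\newcommand{\sY}{{\mathcal{Y}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\fAut}{\widehat{\operatorname{Aut}}}
\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\faut}{\widehat{\mathfrak{aut}}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\nd}{\mathrm{nd}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
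\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Stability groups are Lie groups]{Stability Groups of Nondegenerate Real-Analytic Sets Are Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Finite jet determination, stability group, infinite type, noncoherent subvariety}
\subjclass[2020]{32V40 (Primary), 32C07, 32H02, 32M05 (Secondary)}

\begin{document}

\begin{abstract}
Let $M \subset \C^n$ be a connected real-analytic generic submanifold that is holomorphically nondegenerate and of finite type somewhere. We prove that at every point $p$ of $M$, of finite type or not, the local automorphisms are determined by a finite jet whose order is locally bounded in $p$, and that they form a Lie group in the natural topology. Both statements hold more generally for a singular real-analytic subvariety, coherent or not, at every limit of nondegenerate regular points. An example hypersurface in $\C^2$ shows that at a point of infinite type the group need not be algebraic.
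\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

A nondegenerate real submanifold of $\C^n$ has few symmetries, and two things are expected of the local biholomorphisms that preserve it and fix a point $p$. They should be determined by finitely many derivatives at $p$, and they should form a Lie group. At points of finite type, both facts are proved by reflecting along Segre varieties, whose iterates fill an open set. This method breaks down at a point of infinite type, and at a singular point of a real-analytic subvariety. Two further difficulties appear at such points. Formal automorphisms may diverge, so a description of the formal group does not describe the convergent one. Also, a subvariety need not be coherent, so the equations that describe it at one point need not describe its germs at nearby points. We show that both expectations are met nonetheless, provided $p$ is a limit of nondegenerate points.

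For Levi-nondegenerate hypersurfaces, the theory goes back to Cartan, Tanaka, and Chern--Moser~\cite{CM}. At points of \emph{finite type} it is now well understood in every codimension. Baouendi--Ebenfelt--Rothschild~\cite{BER99} treated finitely nondegenerate manifolds, and Baouendi--Mir--Rothschild~\cite{BMR} proved finite jet determination for holomorphically nondegenerate ones. Lamel--Mir~\cite{LM07} obtained the Lie group structure and a locally bounded jet order for essentially finite manifolds, and Juhlin--Lamel~\cite{JL:min} obtained the Lie group structure for holomorphically nondegenerate ones. At points of \emph{infinite type}, the known general results concern hypersurfaces. Finite jet determination is due to Ebenfelt--Lamel--Zaitsev~\cite{ELZ} in $\C^2$, and to Juhlin--Lamel~\cite{JL:nonmin} in $\C^n$, who also parametrized the formal automorphisms. Kossovskiy--Shafikov~\cite{KS} then showed that formal automorphisms can diverge at such points.

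As far as we know, three questions at points of infinite type have remained open. Does finite jet determination hold in higher codimension? Is the jet order locally bounded? Is the group of convergent automorphisms a Lie group, even for a hypersurface? See the surveys \cite{Zaitsev,LM:survey} for this circle of problems, and \cite{BER:book} for the basic notions of CR geometry.

Let $X$ be a real-analytic subvariety of an open set in $\C^n$, and let $p \in X$. The \emph{stability group} $\Aut(X,p)$ consists of the germs of biholomorphisms of $(\C^n,p)$ that preserve the germ $(X,p)$. It carries the natural inductive limit topology, in which a sequence converges if it converges uniformly on some neighborhood of $p$. Write $\fAut(X,p)$ for the group of formal automorphisms. Write $\aut(X,p)$ for the real Lie algebra of germs of holomorphic vector fields that vanish at $p$ and whose real parts are tangent to $X$. Let $G^k$ be the Lie group of $k$-jets of biholomorphisms of $(\C^n,p)$, and let $j^k_p$ be the jet map. For submanifolds, we answer all three questions.

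\begin{thm} \label{thm:mainmfld}
Let $M \subset \C^n$ be a connected real-analytic generic submanifold that is holomorphically nondegenerate and of finite type at some point. Then:
\begin{enumerate}[(i)]
\item For every compact $K \subset M$ there is a $k$ such that, for every $p \in K$, the elements of $\fAut(M,p)$ are determined by their $k$-jets at $p$.
\item For every $p \in M$, the group $\Aut(M,p)$ with its natural topology is a finite-dimensional Lie group with Lie algebra $\aut(M,p)$.
\end{enumerate}
\end{thm}

Neither hypothesis can be dropped. Both conclusions fail for the product of a sphere with $\C$, which is holomorphically degenerate, and for the product of a sphere with $\R$, which is nowhere of finite type. The order $k$ cannot be bounded in terms of $n$; see Example~\ref{ex:order}. In the finite type cases treated in \cite{BER99,LM07}, the jets of the automorphisms form a real algebraic group. Example~\ref{ex:stokes} shows that this is false at points of infinite type, already in $\C^2$.

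Smoothness at $p$ plays no role in the proof. Call a point $q \in X$ \emph{nondegenerate} if near $q$ the set $X$ is a generic submanifold that is of finite type and finitely nondegenerate at $q$. These points form an open subset $X_{\nd}$ of $X$, whose closure in $X$ we write as $\overline{X_{\nd}}$. Our main result is the following.

\begin{thm} \label{thm:main}
Let $X$ be a real-analytic subvariety of an open set in $\C^n$. Then:
\begin{enumerate}[(i)]
\item For every compact $K \subset \overline{X_{\nd}}$ there is a $k \geq 1$ such that $j^k_p$ is injective on $\fAut(X,p)$ for every $p \in K$.
\item For such $p$ and $k$, the group $j^k_p \Aut(X,p)$ is a closed Lie subgroup of $G^k$ with Lie algebra $j^k_p \aut(X,p)$. Every element of this group has a neighborhood on which the corresponding automorphisms are holomorphic on a common neighborhood of $p$ and depend real-analytically on their $k$-jets. In particular, $j^k_p$ is a homeomorphism of $\Aut(X,p)$ onto its image.
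\end{enumerate}
\end{thm}

For $M$ as in Theorem~\ref{thm:mainmfld}, the set $M_{\nd}$ is dense (see \cite[Chapters 1 and 11]{BER:book}), so Theorem~\ref{thm:main} contains Theorem~\ref{thm:mainmfld}. Part (i) also shows that two equivalences $(X,p) \to (X',p')$ with the same $k$-jet coincide. For a noncoherent $X$, jet determination may fail at points of $X$ arbitrarily close to $\overline{X_{\nd}}$; see Example~\ref{ex:umbrella}.

Our treatment of noncoherence comes from Lebl~\cite{Lebl}. To control the dimension of the Segre varieties of a noncoherent set, he normalizes one fixed complexification, so that every branch becomes a point of a single complex space. He then studies the invariant on that space and returns to $X$ by a finite map. We do the same with the order of vanishing of infinitesimal automorphisms. These vector fields satisfy one linear system with meromorphic coefficients on all the relevant branches. Complete systems for CR maps go back to Han~\cite{Han}, and singular ones were used in \cite{ELZ}. The passage between formal diffeomorphisms and vector fields is standard; see Rib\'on~\cite{Ribon} for its use in finite determination. The two main new steps are a locally uniform bound on the order of formal solutions (Proposition~\ref{prop:order}), and the fact that a convergent automorphism near the identity has a convergent logarithm (Proposition~\ref{prop:log}).

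We collect standard facts in \S~\ref{sec:prelim} and construct the linear system in \S~\ref{sec:branches}. Part (i) of Theorem~\ref{thm:main} is proved in \S~\ref{sec:jets}, and part (ii) in \S~\ref{sec:lie}. The examples are in \S~\ref{sec:examples}.

\section{Preliminaries} \label{sec:prelim}

Nothing in this section is new. We use without comment the basic theory of complex subvarieties, including normalization and Cartan's Theorems A and B \cite{GR}, and resolution of singularities over relatively compact sets \cite{BM}.

Write $w = (z,\zeta)$ for the variables in $\C^n \times \C^n$. Put $\iota(z) = (z,\bar z)$ and $\sigma(z,\zeta) = (\bar\zeta,\bar z)$. The \emph{complexification} $\sX_p$ of $(X,p)$ is the smallest germ of a complex subvariety at $\iota(p)$ that contains the image of $(X,p)$ under $\iota$. It is $\sigma$-invariant, and its $\sigma$-fixed points are exactly that image.

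\begin{defn}
A holomorphic or formal vector field on $\C^n \times \C^n$ is \emph{split} if it has the form $a(z) \cdot \partial_z + b(\zeta) \cdot \partial_\zeta$. It is \emph{tangent} to a germ of a subvariety if it preserves the ideal of that germ, in the formal power series ring when the field is formal. For a map $\phi(z)$ and a vector field $V = a(z)\cdot\partial_z$, write
\begin{equation}
\phi^\C = \bigl(\phi(z),\bar\phi(\zeta)\bigr), \qquad
V^\C = a(z)\cdot\partial_z + \bar a(\zeta)\cdot\partial_\zeta .
\end{equation}
The group $\fAut(X,p)$ consists of the formal biholomorphisms $\phi$ of $(\C^n,p)$ for which $\phi^\C$ preserves the formal ideal of $\sX_p$. The Lie algebra $\faut(X,p)$ consists of the formal fields $V$ vanishing at $p$ for which $V^\C$ is tangent to $\sX_p$.
\end{defn}

The convergent elements of these two sets are $\Aut(X,p)$ and $\aut(X,p)$. We write $\exp V$ for the time-one flow of $V$.

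\begin{lemma} \label{lemma:formal}
Let $k \geq 1$. The map $j^k_p$ is injective on $\fAut(X,p)$ if and only if it is injective on $\faut(X,p)$. In that case $j^k_p \fAut(X,p)$ is a closed Lie subgroup of $G^k$ with Lie algebra $j^k_p \faut(X,p)$.
\end{lemma}

\begin{proof}
Let $I$ be the formal ideal of $\sX_p$ and $\fm$ the maximal ideal. By Krull's theorem, preserving $I$ is the same as preserving $I + \fm^{l+1}$ for all $l$. Hence $\exp$ takes $\faut(X,p)$ into $\fAut(X,p)$. If $\phi$ has the $k$-jet of the identity, then $\phi^\C$ acts unipotently modulo each $\fm^{l+1}$. So $\phi = \exp V$ for a unique $V$ with $j^k_p V = 0$, and $V^\C$ preserves every subspace that $\phi^\C$ preserves modulo $\fm^{l+1}$. The first claim follows.

Let $H_l \subset G^l$ be the real algebraic group of jets that preserve $I + \fm^{l+1}$. For fixed $l$, the images in $G^l$ of the groups $H_{l'}$, $l' \geq l$, are semialgebraic subgroups. They are therefore closed and have finitely many components. They decrease with $l'$, so they stabilize at a group $H_l'$. The maps $H_{l+1}' \to H_l'$ are onto, and so are the maps of their Lie algebras. The two inverse limits are $\fAut(X,p)$ and $\faut(X,p)$, which proves the second claim.
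\end{proof}

We need only one result from CR geometry.

\begin{thm}[Baouendi--Ebenfelt--Rothschild \cite{BER99}] \label{thm:BER}
If $q \in X_{\nd}$, then $j^k_q$ is injective on $\fAut(X,q)$ for some $k$.
\end{thm}

Consequently, for $q \in X_{\nd}$,
\begin{equation} \label{eq:findim}
\text{the formal split fields tangent to $\sX_q$ form a finite-dimensional space.}
\end{equation}
Indeed, this space is invariant under the conjugation induced by $\sigma$, so it is spanned by fields of the form $V^\C$. By Lemma~\ref{lemma:formal}, such a field is zero if its $k$-jet is zero.

Finally, we recall three facts about formal power series.

\begin{lemma} \label{lemma:series}
\leavevmode
\begin{enumerate}[(i)]
\item A formal vector field tangent to a germ of a complex subvariety is a finite sum $\sum f_i \xi_i$, where the $f_i$ are formal series and the $\xi_i$ are convergent fields tangent to the germ. If the field vanishes at the base point, the $\xi_i$ can be chosen to vanish there.
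\item Let $g \colon (\C^d,0) \to (\C^n,0)$ be holomorphic of generic rank $n$, and let $f$ be a formal series. If $f \circ g = 0$, then $f = 0$. If $f \circ g$ converges, then $f$ converges.
\item Let $F(u,Z)$ be a convergent vector-valued series, where $Z \in \C^r$. Let $\hat Z(u)$ be a formal solution of $F = 0$ with $\hat Z(0) = 0$. If some $r \times r$ minor of $\partial_Z F\bigl(u,\hat Z(u)\bigr)$ is nonzero, then $\hat Z$ converges.
\end{enumerate}
\end{lemma}

\begin{proof}
The convergent fields in (i) form the kernel of a map of finitely generated modules, so (i) follows from the flatness of completion. For (ii), see Eakin--Harris~\cite{EH}. For (iii), Artin's theorem \cite{Artin} gives convergent solutions $Z_j$ that agree with $\hat Z$ to order $j$. We have $0 = F(u,Z_j) - F(u,\hat Z) = R_j\,(Z_j - \hat Z)$, where the matrix $R_j$ agrees with $\partial_Z F(u,\hat Z)$ to order $j$. For large $j$ it has rank $r$, and so $Z_j = \hat Z$.
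\end{proof}

\section{Branches of the complexification} \label{sec:branches}

The germs $\sX_p$ need not be the germs of a single complex subvariety. We first find finitely many subvarieties whose branches can replace them.

Let $U$ be a polydisc in $\C^n$ and let $P = U \times \{ \bar z : z \in U\}$. Call an irreducible complex subvariety $\sS \subset P$ \emph{admissible} if its germ at $\iota(q)$ is $\sX_q$ for some $q \in X_{\nd}$. A \emph{branch} of $\sS$ is an irreducible component of one of its germs. If $\nu \colon \widetilde\sS \to \sS$ is the normalization, then the branches at $w$ are the images of the germs $(\widetilde\sS,\eta)$ for $\eta \in \nu^{-1}(w)$.

\begin{lemma} \label{lemma:branch}
Every point of $X$ is the center of a polydisc $U$ with the following property. For each compact $K \subset U \cap \overline{X_{\nd}}$, there are finitely many admissible subvarieties of $P$ such that, for every $p \in K$, one of them has a branch $\sB$ at $\iota(p)$ to which every formal vector field tangent to $\sX_p$ is tangent.
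\end{lemma}

\begin{proof}
For small $U$, complexifying real equations of $X$ gives a $\sigma$-invariant subvariety $\sS_0 \subset P$ whose $\sigma$-fixed points are $\iota(X \cap U)$. Let $\sS_{j+1}$ be the singular locus of $\sS_j$. For $q \in X_{\nd} \cap U$, let $j(q)$ be the largest $j$ with $\iota(q) \in \sS_j$. This function is upper semicontinuous and bounded, so it is locally constant on a dense open subset of $X_{\nd} \cap U$. Near a point $q$ of that subset, $\sS_{j(q)}$ is a $\sigma$-invariant complex manifold whose fixed points are exactly $\iota(X)$. Its germ at $\iota(q)$ is therefore $\sX_q$. Our finite collection consists of the admissible irreducible components of the $\sS_j$ that meet $\iota(K)$.

Let $p \in K$. Apply the same construction near $p$ to a $\sigma$-invariant representative $\sT_0$ of $\sX_p$, obtaining subvarieties $\sT_l$. Choose points $q_i \to p$ of $X_{\nd}$ that lie in the dense open sets of both constructions. After passing to a subsequence, $\sX_{q_i}$ is the germ at $\iota(q_i)$ of one fixed component $\sS$ of some $\sS_j$. It is also the germ of a representative of one fixed component $\sB'$ of some germ $\bigl(\sT_l,\iota(p)\bigr)$.

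The variety $\sS$ belongs to our collection. As $\nu$ is finite, we may assume that the preimages of $\iota(q_i)$ converge to a point $\eta \in \widetilde\sS$. Let $\sB$ be the branch given by $\eta$. The irreducible germs $\sB$ and $\sB'$ have representatives that share open subsets arbitrarily near $\iota(p)$, so $\sB = \sB'$.

The local flow of a convergent field tangent to $\sT_0$ preserves each $\sT_l$ and each of its components. Such a field is thus tangent to $\sB$. The same holds for formal fields by Lemma~\ref{lemma:series}(i).
\end{proof}

Next we derive the linear system. For a split field $W$, let $j^m W$ denote the vector of all derivatives of order at most $m$ of its coefficients.

\begin{prop} \label{prop:system}
Let $\sS \subset P$ be admissible. There exist integers $m \geq 1$ and $r \geq 0$, a choice $Y(W)$ of $r$ entries of $j^{m-1}W$, a function $\delta \in \sO(P)$ not identically zero on $\sS$, and a matrix $B$ with $\delta B$ holomorphic on $P$, such that the following hold.
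\begin{enumerate}[(i)]
\item If a formal split field $W$ is tangent to a branch $\sB$ of $\sS$, then
\begin{equation} \label{eq:complete}
\delta \, j^m W = (\delta B) \, Y(W) \quad \text{modulo the ideal of $\sB$.}
\end{equation}
\item The set $\sS^\circ = \sS \setminus \{\delta = 0\}$ is a manifold on which $z$ and $\zeta$ are submersions. For $w \in \sS^\circ$, let $\sG_w$ be the Lie algebra of germs at $w$ of holomorphic split fields tangent to $\sS$. Then $W \mapsto Y(W)(w)$ is an isomorphism of $\sG_w$ onto $\C^r$.
\end{enumerate}
\end{prop}

The first derivatives of $Y(W)$ are entries of $j^m W$. So \eqref{eq:complete} implies that $Y = Y(W)$ satisfies, on $\sB$, a system
\begin{equation} \label{eq:connection}
dY = A Y ,
\end{equation}
where $\delta A$ is a fixed matrix of holomorphic $1$-forms. Here and below, such an equation is understood after multiplication by $\delta$. By (ii), the algebras $\sG_w$ form a local system on $\sS^\circ$, and \eqref{eq:connection} describes its parallel transport.

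\begin{proof}
Let $d = \dim \sS$. Let $R$ be the integral domain of restrictions to $\sS$ of functions in $\sO(P)$, and let $Q$ be its field of fractions. By Cartan's theorems, there are finitely many $\rho_j \in \sO(P)$ that vanish on $\sS$, and holomorphic fields $\xi_1,\ldots,\xi_d$ on $P$ tangent to $\sS$, with the following property. Outside a proper subvariety of $\sS$, the set $\sS$ is smooth, the $\rho_j$ generate its ideal, and the $\xi_i$ form a frame of its tangent bundle.

Let $J$ be the free $R$-module on the symbols $\partial_z^\alpha a_i$ and $\partial_\zeta^\alpha b_i$. The $\xi_i$ act on $J$ by the product rule and the chain rule. Consider the countably many \emph{relations}
\begin{equation}
\xi_{i_1} \cdots \xi_{i_l} \bigl( a \cdot \partial_z \rho_j + b \cdot \partial_\zeta \rho_j \bigr) \in J, \qquad l \geq 0 .
\end{equation}
A formal split field tangent to a branch satisfies all the relations on that branch. At a point $w$ outside the proper subvariety above, a formal split field is tangent to $\sS$ if and only if its derivatives at $w$ annihilate the values of all the relations at $w$. So the space of such fields is the dual of the space spanned by the symbols modulo these values.

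Let $N$ be the quotient of $Q \otimes_R J$ by the relations. We claim that $\dim_Q N < \infty$. Form all minors from finitely many relations and symbols, and keep those that are nonzero in $R$. There are countably many. As $\sS$ is admissible, it contains a piece of $\iota(X_{\nd})$ as a maximally totally real submanifold. By Baire's theorem, this piece has a point $w$, outside the proper subvariety, at which none of the minors vanishes. Every finite family of relations and symbols then has the same rank at $w$ as over $Q$. By \eqref{eq:findim}, finitely many symbols span all the others modulo the values of the relations at $w$. By the equality of ranks, they span $N$. This proves the claim.

Choose a basis $Y$ of $N$ consisting of $r$ symbols, and choose $m \geq 1$ larger than their orders. Express the symbols of order at most $m$ in this basis and clear denominators. This gives $\delta$ and $B$ satisfying (i). The projections $z$ and $\zeta$ have generic rank $n$ on $\sS$, because $X$ is generic at its nondegenerate points. After multiplying $\delta$ by a nonzero element of $R$, we may assume that $\sS^\circ$ misses the proper subvariety above and that $z$ and $\zeta$ are submersions on it.

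The $\xi_i$ act on $N$ compatibly with their brackets, and \eqref{eq:connection} expresses this action in the basis $Y$. Hence \eqref{eq:connection} is integrable on $\sS^\circ$, and it has a unique local solution $Y$ with any given value at $w$. Evaluate the symbols of order at most $m$ as the functions $BY$. The identities that hold in $N$ give
\begin{equation}
d(\partial_z^\alpha a_i) = \sum_j (\partial_z^{\alpha+e_j} a_i) \, dz_j \qquad \text{on $\sS^\circ$, for $|\alpha| < m$.}
\end{equation}
As $z$ is a submersion, $a$ is a function of $z$ alone, and its derivatives are the functions assigned to the corresponding symbols. The same holds for $b$ and $\zeta$. The relations with $l = 0$ show that the resulting split field is tangent to $\sS$. So the map in (ii) is onto. If $W \in \sG_w$ and $Y(W)(w) = 0$, then $Y(W)$ vanishes on $\sS$ near $w$ by \eqref{eq:connection}. Then $W$ vanishes on $\sS$ by \eqref{eq:complete}, and so $W = 0$, again because $z$ and $\zeta$ are submersions.
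\end{proof}

\begin{remark}
Nondegeneracy is used in this paper only through genericity and \eqref{eq:findim}. Theorem~\ref{thm:main} thus holds with $X_{\nd}$ replaced by any open subset of $X$ that is a generic submanifold on which \eqref{eq:findim} holds. In particular, if a connected real-analytic generic submanifold has finite jet determination for formal automorphisms at each point of a nonempty open subset, then both conclusions of Theorem~\ref{thm:mainmfld} hold for it.
\end{remark}

\section{The jet order is locally bounded} \label{sec:jets}

The order of a vector of formal series is the least order of its components. The order of a formal solution of a singular ordinary differential equation is a root of the indicial polynomial, and in a family of equations these roots can be unbounded. In the next proof, the solution is also a series in the parameters. Its order must then be a root for all values of the parameters at once. The elimination steps are the usual ones for $D$-finite series, see \cite{Lipshitz}.

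\begin{prop} \label{prop:order}
Let $\sY$ be a complex manifold, $\delta$ a holomorphic function on $\sY$ with nowhere dense zero set, and $A_0$ an $r \times r$ matrix of holomorphic $1$-forms. For every compact $L \subset \sY$ there is a $k$ such that every nonzero formal solution of $\delta \, dY = A_0 Y$ at a point of $L$ has order at most $k$.
\end{prop}

\begin{proof}
We use induction on $d = \dim \sY$, the case $d = 0$ being trivial. Pulling back by a proper modification preserves the form of the system. It also takes a nonzero formal solution to a nonzero formal solution, of no smaller order, at each preimage point. By resolution of singularities, we may thus assume that $\{\delta = 0\}$ has normal crossings near $L$. Where $\delta \neq 0$, a nonzero formal solution has order $0$. It is therefore enough to work in a coordinate polydisc with coordinates $(x,t) \in \C^{d-1} \times \C$, and to bound the order at points of a compact subset of $\{t = 0\}$.

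Let $y$ be one of the components of $Y$, and let $\xi$ be one of the fields $t\partial_t, \partial_{x_1},\ldots,\partial_{x_{d-1}}$. The system expresses each of $y, \xi y, \ldots, \xi^r y$ as a combination of the $r$ components of $Y$. The coefficients are quotients of holomorphic functions on the polydisc and do not depend on the solution. These $r+1$ expressions are linearly dependent. Hence every formal solution, at every point, satisfies
\begin{equation} \label{eq:scalar}
\sum_{j=0}^r c_{\xi,j}(x,t) \, \xi^j y = 0
\end{equation}
for fixed holomorphic functions $c_{\xi,j}$ that are not all zero. After dividing by a power of $t$, we may assume that for each $\xi$ the functions $c_{\xi,j}(x,0)$ are not all zero.

Suppose that $y$ is nonzero and is centered at $(x_0,0)$. Write $y = t^v y_v(x) + O(t^{v+1})$, where $y_v$ is a nonzero formal series at $x_0$. For $\xi = t\partial_t$, the coefficient of $t^v$ in \eqref{eq:scalar} gives
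\begin{equation}
\Bigl( \sum_j c_{\xi,j}(x,0) \, v^j \Bigr) y_v(x) = 0 .
\end{equation}
So the first factor vanishes identically in $x$. Fix a value of $x$ at which some $c_{\xi,j}(x,0)$ is nonzero. Then $v$ is a root of a fixed nonzero polynomial, and so $v$ is bounded independently of $x_0$ and of the solution.

For $\xi = \partial_{x_i}$, the coefficient of $t^v$ gives
\begin{equation}
\sum_j c_{\xi,j}(x,0) \, \partial_{x_i}^j y_v = 0 .
\end{equation}
Let $m_i$ be the order of this equation and $g_i \not\equiv 0$ its leading coefficient. As $y_v \neq 0$, we have $m_i \geq 1$. Let $Y'$ be the vector of the derivatives $\partial^\beta y_v$ with $\beta_i < m_i$ for all $i$. Differentiate the equations and use induction on $|\beta|$. We find that any derivative $\partial^\beta y_v$, multiplied by a suitable power of $g_1 \cdots g_{d-1}$, is a combination of the components of $Y'$ with fixed holomorphic coefficients. Thus $Y'$ is a nonzero formal solution of a fixed system of the original form in $d-1$ variables. By induction its order is bounded, and hence so is the order of $y_v$. The order of $y$ is at most $v$ plus the order of $y_v$.
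\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We may assume that $K$ lies in a polydisc as in Lemma~\ref{lemma:branch}. Let $\sS$ be one of the finitely many subvarieties given by that lemma, with the data of Proposition~\ref{prop:system}. Let $h \colon \sY \to \sS$ be a resolution of singularities over a neighborhood of $\iota(K)$. It factors through the normalization, by a proper map that is onto over this neighborhood. Pull \eqref{eq:connection} back by $h$, and let $k_0$ be the bound of Proposition~\ref{prop:order} for the compact set $h^{-1}\bigl(\iota(K)\bigr)$.

Let $p \in K$ be a point whose branch $\sB$ belongs to $\sS$. This branch is given by a point $\eta$ of the normalization. Choose $\eta' \in \sY$ above $\eta$, so that $h$ maps $(\sY,\eta')$ into $\sB$. Let $V \in \faut(X,p)$ be nonzero. Then $V^\C$ is tangent to $\sB$, and $Y(V^\C) \circ h$ is a formal solution at $\eta'$ of the pulled-back system.

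This solution is nonzero. Otherwise \eqref{eq:complete} would give $V^\C \circ h = 0$, and since $z \circ h$ has generic rank $n$, Lemma~\ref{lemma:series}(ii) would give $V = 0$. So the solution has order at most $k_0$, and $V$ has order at most $k_0+m$. Let $k$ be the largest of the finitely many numbers $k_0+m$, and apply Lemma~\ref{lemma:formal}.
\end{proof}

\section{The stability group is a Lie group} \label{sec:lie}

Fix $p \in \overline{X_{\nd}}$ and assume that $p = 0$. We now know that $\faut(X,0)$ is finite-dimensional. The second part of the main theorem rests on the following statement.

\begin{prop} \label{prop:log}
There is a neighborhood $\sU$ of $0$ in $\faut(X,0)$ such that if $V \in \sU$ and $\exp V$ converges, then $V$ converges.
\end{prop}

The statement is false without the restriction to $\sU$, as Example~\ref{ex:stokes} shows. The idea of the proof is that at a point $q \in \sS^\circ$, the equation $\exp W = (\exp V)^\C$ is an equation in the finite-dimensional Lie algebra $\sG_q$. We show that it degenerates only at a polynomial rate as $q \to 0$ along a suitable family of curves. After rescaling the unknown, it becomes a holomorphic equation to which Lemma~\ref{lemma:series}(iii) applies.

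Let $\sS$ and $\sB$ be given by Lemma~\ref{lemma:branch} for the point $0$, let $d = \dim \sS$, and use the notation of Proposition~\ref{prop:system}. If $r = 0$, then $\faut(X,0) = 0$, so assume that $r \geq 1$. Fix a representative of $\sB$ in a small ball. As $\sS^\circ$ is smooth, a path in $\sS^\circ$ that starts on $\sB$ and stays in the ball stays on $\sB$.

For $w \in \sS^\circ$ and $y \in \C^r$, let $W \in \sG_w$ be the field with $Y(W)(w) = y$. Let $\ad_w(y)$ be the matrix of $[W,\,\cdot\,]$ on $\sG_w \cong \C^r$. The $(m-1)$-jet of a bracket is bilinear in the $m$-jets of the two fields. By \eqref{eq:complete}, $\delta(w)^2 \ad_w(y)$ is therefore the restriction of a matrix that is holomorphic in $w \in P$ and linear in $y$.

\begin{lemma} \label{lemma:chart}
There exist a closed polydisc $\Omega \subset \C^{d-1}$ centered at $0$, a holomorphic map $\gamma(x,t)$ of generic rank $d$ from a neighborhood of $\Omega \times \{0\}$ to $\sB$ with $\gamma(x,0) = 0$, an integer $\mu \geq 0$, and a ball $\sU \subset \faut(X,0)$ centered at $0$, such that the following hold for $V \in \sU$.
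\begin{enumerate}[(i)]
\item $\delta \circ \exp(V^\C) \circ \gamma = t^\mu \bigl( u(V,x) + O(t) \bigr)$, where $u$ is bounded away from zero on $\sU \times \Omega$.
\item The characteristic polynomial of $\ad_\gamma\bigl(Y(V^\C) \circ \gamma\bigr)$, whose coefficients are a priori formal Laurent series in $t$, has constant coefficients. Its roots have modulus at most $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Blow up the origin in $\sB$ and normalize. The preimage of the origin has pure codimension one, so the resulting space is smooth at its generic points. Near such a point, choose coordinates $(x,t)$ in which this preimage is $\{t = 0\}$ and $\delta$ pulls back to $t^\mu$ times a unit. Let $\gamma$ be the map to $\sB$. For every formal series $f$, the composition $f \circ \gamma$ is a series in $t$ with coefficients holomorphic in $x$.

Let $\xi$ be a convergent field that is tangent to $\sB$ and vanishes at $0$. Its flow lifts to the normalized blow-up and preserves the preimage of the origin. So $\xi$ lifts to a holomorphic field tangent to $\{t = 0\}$. Consequently, if $t^\mu$ divides $f \circ \gamma$, then it divides $(\xi f) \circ \gamma$. By Lemma~\ref{lemma:series}(i), the same is true with $V^\C$ in place of $\xi$. Now $\delta \circ \exp(V^\C) = \sum_j (V^\C)^j \delta / j!$, where the sum converges coefficientwise. So $t^\mu$ divides $\delta \circ \exp(V^\C) \circ \gamma$. The coefficient of $t^\mu$ is continuous in $(V,x)$ and nonzero for $V = 0$. This gives (i).

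Let $\chi(w,y)$ be a coefficient of the characteristic polynomial of $\ad_w(y)$. The $\sG_w$ form a local system of Lie algebras, so $\chi$ is constant along every local solution of \eqref{eq:connection}. A solution passes through every point of $\sS^\circ \times \C^r$. Hence $d_w\chi + \partial_y \chi \cdot Ay = 0$ identically on $\sS^\circ \times \C^r$. Pull this identity back by $\gamma$ and substitute the formal solution $Y(V^\C) \circ \gamma$. We find that $\chi\bigl(\gamma, Y(V^\C) \circ \gamma\bigr)$ has zero differential, so it is a constant. Except for the leading coefficient, this constant is a homogeneous polynomial of positive degree in $V$. Shrinking $\sU$ gives (ii).
\end{proof}

Fix $V \in \sU$. Let $W_N$ be the Taylor polynomial of $V^\C$ of degree $N$, and let $Y_N = Y(W_N)$. The field $W_N$ is split, but it need not be tangent to $\sB$. For $x \in \Omega$ and small $t \neq 0$, write $q = \gamma(x,t)$ and $\tau = |t|$. Then $q \in \sS^\circ$.

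Given $y \in \C^r$, let $W \in \sG_q$ be the field with $Y(W)(q) = y$, and continue $W$ analytically along its own integral curve $w(s)$ from $q$, for real $s \geq 0$. In other words, solve the system
\begin{equation} \label{eq:spray}
\dot w = W(w), \qquad \dot Y = A(\dot w) Y
\end{equation}
on $\sS^\circ \times \C^r$ with initial value $(q,y)$, where $W(w)$ is read off from $B(w)Y$. Let $\psi_s \colon (\C^{2n},q) \to \bigl(\C^{2n},w(s)\bigr)$ be the germ of the flow of the continued field. If the solution exists for $0 \leq s \leq 1$, put
\begin{equation}
E(q,y) = j^m \psi_1 (q) .
\end{equation}
The jet $j^m\psi_s(q)$ solves the variational equations, whose coefficients are the entries of $j^m W\bigl(w(s)\bigr) = B\bigl(w(s)\bigr) Y(s)$. So $E$ is holomorphic where it is defined.

\begin{lemma} \label{lemma:estimate}
There is an integer $c \geq m$, depending only on $m$, $r$, and $\mu$, with the following property. Let $N \geq 2c$, and let $\tau > 0$ be sufficiently small, depending on $V$ and $N$. Then for all $x \in \Omega$ and all $e \in \C^r$ with $|e| \leq \tau^{2c}$, the map $E$ is defined at $(q,y)$, where $y = Y_N(q) + e$, and
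\begin{align}
\bigl| E(q,y) - j^m (\exp W_N)(q) \bigr| & \leq \tau^{-c} \bigl( |e| + \tau^N \bigr), \label{eq:close} \\
\bigl| \partial_y E(q,y) \, e' \bigr| & \geq \tau^c |e'| \qquad \text{for all } e' \in \C^r . \label{eq:lower}
\end{align}
\end{lemma}

\begin{proof}
Write $\epsilon = |e| + \tau^N$. The exponents $c_1, c_2, \ldots$ below depend only on $m$, $r$, and $\mu$, and $c$ will be chosen larger than all of them. The constants $C$ may depend on $V$ and $N$, but not on $x$, $t$, or $e$.

Let $w_N(s) = \exp(sW_N)(q)$. The maps $\exp(sW_N)$ and $\exp(sV^\C)$ have the same $N$-jet at $0$. By Lemma~\ref{lemma:chart}(i), applied to $sV$, we have for $0 \leq s \leq 1$
\begin{equation} \label{eq:region}
|w_N(s)| \leq C\tau, \qquad \bigl|\delta\bigl(w_N(s)\bigr)\bigr| \geq \tau^\mu / C .
\end{equation}
The field $V^\C$ satisfies \eqref{eq:complete} and agrees with $W_N$ to order $N$. So at any point $w \in \sB$ that satisfies bounds of the form \eqref{eq:region},
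\begin{equation} \label{eq:approx}
|B(w)| \leq C\tau^{-\mu}, \qquad \bigl| j^m W_N(w) - B(w) Y_N(w) \bigr| \leq C \tau^{N-m-\mu} .
\end{equation}

Let $T = \ad_q(y)$, so that $\|T\| \leq C\tau^{-2\mu}$. The coefficients of the characteristic polynomial of $T$ differ from the constants in Lemma~\ref{lemma:chart}(ii) by at most $C\tau^{-c_1}\epsilon$. Hence, for $c > c_1$ and small $\tau$, the eigenvalues of $T$ have modulus at most $1$. By Cramer's rule for the resolvent and Cauchy's formula,
\begin{equation} \label{eq:funcalc}
\|g(T)\| \leq C\tau^{-2\mu r} \max_{|\lambda| = 2} |g(\lambda)|
\end{equation}
for every function $g$ holomorphic near $\{|\lambda| \leq 2\}$.

We now follow the solution of \eqref{eq:spray}. Suppose that it exists on an interval $[0,s_1] \subset [0,1]$ and satisfies there
\begin{equation} \label{eq:bootstrap}
|w(s) - w_N(s)| \leq \tau^{\mu+1}, \qquad \bigl| j^m W\bigl(w(s)\bigr) - j^m W_N\bigl(w(s)\bigr) \bigr| \leq 1 .
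\end{equation}
By \eqref{eq:approx}, both inequalities are strict at $s = 0$ if $c$ is large. Under \eqref{eq:bootstrap}, the point $w(s)$ satisfies bounds of the form \eqref{eq:region}. Also, $j^m W$ is bounded by $C$ along the curve. By the variational equations, the $m$-jets of $\psi_s$ and of its inverse are then bounded by $C$.

Let $\Pi(s)$ be the parallel transport of \eqref{eq:connection} from $q$ to $w(s)$. Take $W' \in \sG_q$ and continue it along the curve. The germ $\psi_s^* W'$ lies in $\sG_q$ and satisfies $\frac{d}{ds}\psi_s^* W' = [W,\psi_s^* W']$. Therefore
\begin{equation} \label{eq:Ad}
\psi_s^* W' = e^{sT} W' \quad \text{in } \sG_q \cong \C^r .
\end{equation}
So $\Pi(s)$ is $e^{sT}$ followed by the push-forward by $\psi_s$. The push-forward of the $(m-1)$-jet of a field involves only the $m$-jet of $\psi_s$. By \eqref{eq:approx} and \eqref{eq:funcalc},
\begin{equation} \label{eq:transport}
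\|\Pi(s)\| + \|\Pi(s)^{-1}\| \leq C\tau^{-c_2} .
\end{equation}

Put $e(s) = Y(s) - Y_N\bigl(w(s)\bigr)$, so that $e(0) = e$. By \eqref{eq:approx}, we have $\dot e = A(\dot w) e + O(\tau^{N-m-\mu})$. Variation of constants and \eqref{eq:transport} give $|e(s)| \leq C\tau^{-c_3}\epsilon$. Using \eqref{eq:approx} once more,
\begin{equation} \label{eq:improved}
\bigl| j^m W\bigl(w(s)\bigr) - j^m W_N\bigl(w(s)\bigr) \bigr| \leq C\tau^{-c_4}\epsilon .
\end{equation}
In particular, $\dot w = W_N(w) + O(\tau^{-c_4}\epsilon)$, and Gronwall's inequality gives
\begin{equation} \label{eq:improved2}
|w(s) - w_N(s)| \leq C\tau^{-c_4}\epsilon .
\end{equation}
Take $c > c_4 + \mu + 1$. As $\epsilon \leq 2\tau^{2c}$, the last two estimates make both inequalities in \eqref{eq:bootstrap} strict for small $\tau$. They also keep $(w,Y)$ in a compact subset of $\sS^\circ \times \C^r$. So the solution exists, and all these estimates hold, on the whole of $[0,1]$.

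By \eqref{eq:improved} and \eqref{eq:improved2}, the coefficients of the variational equations for $\psi_s$ and for $\exp(sW_N)$ differ by at most $C\tau^{-c_4}\epsilon$. Gronwall's inequality gives \eqref{eq:close}.

For \eqref{eq:lower}, let $W' \in \sG_q$ correspond to $e'$, and vary $W$ in the direction $W'$. By the usual formula for the variation of a flow and by \eqref{eq:Ad}, the variation of $\psi_1$ is $D\psi_1 \cdot W''$, where
\begin{equation}
W'' = \int_0^1 \psi_s^* W' \, ds = g(T) W', \qquad g(\lambda) = \frac{e^\lambda - 1}{\lambda} .
\end{equation}
The $m$-jets of $\psi_1$ and of its inverse are bounded. Hence $|j^{m-1}W''(q)| \leq C \, |\partial_y E(q,y) \, e'|$, and the left side is at least $|g(T)e'|$. The function $g$ has no zeros in $\{|\lambda| \leq 2\}$. Applying \eqref{eq:funcalc} to $1/g$ gives \eqref{eq:lower}, provided $c > 2\mu r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:log}]
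Let $V \in \sU$ and suppose that $\phi = \exp V$ converges. Put $N_0 = 2c+m$ and define
\begin{equation}
F(x,t,Z) = E\bigl( q, Y_{N_0}(q) + t^{2c} Z \bigr) - j^m \phi^\C(q), \qquad q = \gamma(x,t) ,
\end{equation}
for $x$ in the interior of $\Omega$, small $t \neq 0$, and $|Z| < 1$. This is the only place where we use the convergence of $\phi$. By Lemma~\ref{lemma:estimate}, the map $F$ is holomorphic and bounded. It therefore extends holomorphically across $\{t = 0\}$.

Define a formal series $\hat Z(x,t)$, and convergent series $Z_N(x,t)$ for $N \geq N_0$, by
\begin{equation}
Y(V^\C) \circ \gamma = Y_{N_0} \circ \gamma + t^{2c} \hat Z, \qquad
Y_N \circ \gamma = Y_{N_0} \circ \gamma + t^{2c} Z_N .
\end{equation}
All of them are divisible by $t$, and $Z_N \equiv \hat Z$ modulo $t^{N-N_0+1}$. The maps $\exp W_N$ and $\phi^\C$ have the same $N$-jet at $0$. So \eqref{eq:close} with $e = 0$ shows that $F(x,t,Z_N)$ is divisible by $t^{N-c}$. Letting $N \to \infty$, we obtain
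\begin{equation}
F(x,t,\hat Z) = 0 .
\end{equation}

By \eqref{eq:lower}, $|\partial_Z F \cdot e'| \geq \tau^{3c}|e'|$. By the Cauchy--Binet formula, the squared moduli of the $r \times r$ minors of $\partial_Z F$ add up to at least $\tau^{6cr}$. Hence, for each $N$, some minor of $\partial_Z F(x,t,Z_N)$ is not divisible by $t^{3cr+1}$. Taking $N$ large, we see that some minor of $\partial_Z F(x,t,\hat Z)$ is nonzero. By Lemma~\ref{lemma:series}(iii), the series $\hat Z$ converges near $(x,t) = (0,0)$.

Thus $Y(V^\C) \circ \gamma$ converges. As $\delta \circ \gamma$ is $t^\mu$ times a unit, \eqref{eq:complete} shows that $V^\C \circ \gamma$ converges. The map $z \circ \gamma$ has generic rank $n$, so $V$ converges by Lemma~\ref{lemma:series}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By part (i) and Lemma~\ref{lemma:formal}, the map $j^k_p$ identifies $\fAut(X,p)$ with a closed Lie subgroup of $G^k$ whose Lie algebra is $\faut(X,p)$. Shrink $\sU$ so that $\exp$ is a diffeomorphism of $\sU$ onto a neighborhood of the identity in this group. A convergent field has a convergent flow, so Proposition~\ref{prop:log} gives
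\begin{equation}
\Aut(X,p) \cap \exp \sU = \exp\bigl( \sU \cap \aut(X,p) \bigr) .
\end{equation}
Hence the subgroup $\Aut(X,p)$ is a submanifold near the identity, with tangent space $\aut(X,p)$. It is therefore an embedded Lie subgroup, and so it is closed.

The elements near a given $\phi_0 \in \Aut(X,p)$ are the maps $\phi_0 \circ \exp V$ with $V \in \aut(X,p)$ small, and $V$ is a real-analytic function of the $k$-jet of this map. A basis of $\aut(X,p)$ converges on one neighborhood of $p$. The analytic dependence of flows on parameters now gives the remaining claims.
\end{proof}

\section{Examples of stability groups} \label{sec:examples}

\begin{example} \label{ex:order}
The jet order cannot be bounded in terms of the dimension. This is known for smooth hypersurfaces of infinite type, see \cite{Zaitsev}, and it is easy to see for subvarieties. Let $X \subset \C^2$ be given by
\begin{equation}
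\Im z_2^k = |z_1|^2 |z_2|^{2k} .
\end{equation}
Where $z_2 \neq 0$, the equation reads $\Im(-z_2^{-k}) = |z_1|^2$, so $X$ is locally a sphere there, and $0 \in \overline{X_{\nd}}$. For real $s$, the map $\bigl(z_1, z_2(1-sz_2^k)^{-1/k}\bigr)$ adds $s$ to $-z_2^{-k}$. It belongs to $\Aut(X,0)$ and has the $k$-jet of the identity.
\end{example}

\begin{example} \label{ex:umbrella}
For a noncoherent subvariety, jet determination at a point does not pass to all nearby points. We modify an umbrella from \cite{Lebl}. Let $X \subset \C^3$ be given by
\begin{equation}
|z_1|^2 + |z_2|^4 = (z_3 + \bar z_3) |z_2|^2 .
\end{equation}
Where $z_2 \neq 0$, the set $X$ is a sphere in the coordinates $(z_1/z_2,z_2,z_3)$. The rest of $X$ is the line $\{z_1 = z_2 = 0\}$. A point of this line lies in $\overline{X_{\nd}}$ exactly when $\Re z_3 \geq 0$. At these points Theorem~\ref{thm:main} applies, with one $k$ for all of them near the origin. At a point $p$ of the line with $\Re p_3 < 0$, the germ $(X,p)$ is just the line. There the maps $\bigl(z_1,z_2,z_3+(z_3-p_3)^j\bigr)$, $j \geq 2$, show that no finite jet suffices.
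\end{example}

\begin{example} \label{ex:stokes}
We construct a real-analytic hypersurface $M \subset \C^2$, satisfying the hypotheses of Theorem~\ref{thm:mainmfld}, for which $j^k_0\Aut(M,0)$ is not even semialgebraic when $k$ is large. The idea of building such hypersurfaces from a second order equation with an irregular singularity is due to Kossovskiy--Shafikov~\cite{KS}.

Consider, for large $\omega \in \C$, the equation
\begin{equation}
f'' + Q f = 0, \qquad Q(\omega) = 1 + \frac{1}{4\omega^2} .
\end{equation}
Let $H(\omega,\omega')$ be the solution in $\omega$ with value $0$ and derivative $1$ at $\omega'$. Then
\begin{equation} \label{eq:kernel}
H(\omega,\omega') = f_1(\omega) f_2(\omega') - f_2(\omega) f_1(\omega')
\end{equation}
for two solutions with $f_1'f_2 - f_2'f_1 = 1$. If $\omega' = -1/u$ and $\omega = \omega' + s$, then $Q = 1 + u^2/\bigl(4(1-su)^2\bigr)$. So $H = \kappa(u,s)$, where $\kappa$ is holomorphic for small $u$ and $|s| < 10$, has real Taylor coefficients, and satisfies $\kappa(0,s) = \sin s$.

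Put $\omega = -1/z_2$ and consider the equation
\begin{equation} \label{eq:M}
H(\omega,\bar\omega) = 2i |z_1|^2 .
\end{equation}
Write $z_2 = x + ix^2\theta$ with $x$ and $\theta$ real and small. Then $\omega - \bar\omega = 2i\theta/(1+x^2\theta^2)$. So $H(\omega,\bar\omega)/(2i)$ is a real-analytic function of $(x,\theta)$ of the form $\theta(1+\cdots)$, and it is real-valued by \eqref{eq:kernel}. Solving \eqref{eq:M} gives $\theta = \Theta(x,|z_1|^2) = |z_1|^2(1+\cdots)$. Let $M$ be the hypersurface
\begin{equation}
\Im z_2 = (\Re z_2)^2 \, \Theta\bigl(\Re z_2,|z_1|^2\bigr)
\end{equation}
near the origin. It contains the line $\{z_2 = 0\}$, and it is Levi-nondegenerate at $(0,x)$ for small real $x \neq 0$.

Let $s(u)$ be the zero of $\kappa(u,\cdot)$ near $2\pi$, and put $S(\omega) = \omega + s(-1/\omega)$. A solution that vanishes at $\omega$ also vanishes at $S(\omega)$. Hence $f\bigl(S(\omega)\bigr) = b(-1/\omega) f(\omega)$ for all solutions $f$, where $b$ does not depend on $f$. Taking the solution with value $1$ and derivative $0$ at $\omega$, we see that $b$ is holomorphic near $0$, has real Taylor coefficients, and satisfies $b(0) = 1$. By \eqref{eq:kernel}, the substitution $\omega \mapsto S(\omega)$ multiplies the left side of \eqref{eq:M} by $|b(z_2)|^2$. Therefore
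\begin{equation}
\phi(z_1,z_2) = \Bigl( b(z_2) z_1, \; \frac{z_2}{1 - s(z_2) z_2} \Bigr)
\end{equation}
belongs to $\Aut(M,0)$. It is tangent to the identity, so $\phi = \exp V$ for a unique $V \in \faut(M,0)$ with zero $1$-jet.

We claim that $V$ diverges. Its second component is the formal generator $v(\omega)\partial_\omega$ of $S$, where $v = \sum_{j \geq 0} v_j \omega^{-j}$ and $v_0 = 2\pi$. The quotient $f_1/f_2$ is $S$-invariant and has Schwarzian derivative $2Q$. Hence
\begin{equation}
2 (Q \circ S) \, (S')^2 + \{S,\omega\} = 2Q ,
\end{equation}
where $\{S,\omega\}$ is the Schwarzian derivative of $S$. The same identity holds for all iterates of $S$. It then holds for the whole formal flow, since the coefficients of that flow are polynomials in the time. Differentiating at time $0$ gives $v''' + 4Qv' + 2Q'v = 0$, that is,
\begin{equation}
4(j+2) \, v_{j+2} = -(j+1)^3 \, v_j .
\end{equation}
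So $v$ diverges, as claimed.

By Theorem~\ref{thm:main}, the set of real $\lambda$ with $\exp(\lambda V) \in \Aut(M,0)$ is a closed subgroup of $\R$. It is not all of $\R$, because $V \notin \aut(M,0)$. It contains the integers, so it is infinite and discrete. Since $\lambda \mapsto j^k_0 \exp(\lambda V)$ is polynomial, the group $j^k_0 \Aut(M,0)$ is not semialgebraic for any $k$ as in the theorem. Thus ``closed Lie subgroup'' cannot be improved to ``algebraic subgroup'' in Theorem~\ref{thm:main}, and Proposition~\ref{prop:log} fails for large $V$.
\end{example}

\end{document}
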